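\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[A short proof of growth in groups of Lie type]
{A short proof of growth in finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give a short proof of the product theorem of Pyber--Szab\'o and
  Breuillard--Green--Tao: a generating set $S$ of a finite simple group
  $L$ of Lie type satisfies $S^3=L$ or $|S^3|>|S|^{1+\e}$, where $\e>0$
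  depends only on the rank of $L$. The dimensional estimates behind the
  earlier proofs are replaced by a counting argument in linear algebra.
  Twisted groups need no separate treatment.
  \par
  A refinement of the count shows that $1/\e$ is bounded by a
  polynomial in the rank.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric generating set $S$ of a finite group $L$ determines a Cayley
graph $\Gamma(L,S)$, in which $x\in L$ is joined to $sx$ for each $s\in S$.
Its diameter measures how many generators have to be multiplied together to
reach every element of $L$. For simple groups very few are expected to
suffice \cite{BS}.

\begin{conj}[Babai]
  There is an absolute constant $c$ such that all connected Cayley graphs
  of a non-abelian finite simple group $L$ have diameter at most
  $(\log|L|)^c$.
\end{conj}

Helfgott settled the cases $PSL(2,p)$ and $PSL(3,p)$ by showing that
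generating sets grow under multiplication \cite{He1}, \cite{He2}. The groups
$PSL(2,q)$ were treated by Dinai \cite{Di} and Varj\'u \cite{Va}. The general
growth statement, now called the product theorem, is due to Pyber and
Szab\'o \cite{PS} and, independently, to Breuillard, Green and Tao \cite{BGT}.

\begin{thm}[Product theorem] \label{main}
  For every $r$ there is an $\e=\e(r)>0$ such that every generating set $S$
  of a finite simple group $L$ of Lie type of rank $r$ satisfies
  $$
  S^3=L\qquad\text{or}\qquad |S^3|>|S|^{1+\e}\;.
  $$
\end{thm}

Babai's conjecture in bounded rank follows by iteration.

\begin{cor} \label{diameter}
  With $L$ as above, $\diam\Gamma(L,S)<(\log|L|)^{c(r)}$ for all symmetric
  generating sets $S$.
\end{cor}

Our aim is a simpler proof of Theorem~\ref{main}. All the proofs known to
us, including the later accounts in \cite{Br} and \cite{Tao}, rest on
dimensional estimates. If $G$ is the ambient algebraic group and $A$ is a
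generating set which does not grow, these say that a subvariety $V$ of
bounded degree contains not many more than $|A|^{\dim V/\dim G}$ elements of
$A$. Such estimates originate in the work of Larsen and Pink \cite{LP} (see
also \cite{HW}, \cite{Hr}) and of Helfgott \cite{He2}. To prove them one
has to control the images and fibres of morphisms, by effective algebraic
geometry or by ultraproducts. One also has to know that $L$ is sufficiently
dense in $G$.

None of this is needed below. We use no dimensional estimate, no degree of a
variety, no theorem on fibres, no ultraproduct and no Lang--Weil bound. What
we quote are textbook properties of maximal tori, the Landazuri--Seitz bounds,
and the three results of Ruzsa, Freiman and Gowers stated in
Section~\ref{sec:notation}. Pyber and Szab\'o also obtain results about
linear groups which are not simple, and we do not consider those here.

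With one more page of work the argument gives a reasonable exponent.

\begin{thm} \label{polynomial}
  Theorem~\ref{main} holds with $\e(r)=c\,r^{-17}$ for an absolute constant
  $c>0$.
\end{thm}

Examples in \cite{PS} show that $\e(r)$ must be $O(1/r)$. We are not aware of
an earlier lower bound polynomial in $1/r$. The explicit estimates of Bajpai,
Dona and Helfgott \cite{BDH1}, \cite{BDH2} involve products of length at least
exponential in $r$, although they lead to much better exponents in
Corollary~\ref{diameter} than ours.

\subsection{Methods}

The frame of the proof is the pivoting argument of \cite{PS} and \cite{BGT},
which descends from \cite{He2} and from proofs of the sum-product theorem.
Suppose that a symmetric generating set $A$ does not grow. One shows that a
maximal torus $T$ containing a regular element $a$ of $A^4$ already contains
a regular element of $A^2$. The set of such tori is then invariant under
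conjugation by $A$, hence by $L$, and this forces $A$ to be large.

The difficulty is to exclude that $A^2\cap T$ lies in the kernels of the
roots. The earlier proofs bound $|A^2\cap T|$ from below and its singular
part from above. The two bounds are close, and this is why the exact exponent
$\dim V/\dim G$ is needed.

We estimate neither quantity. Suppose that a fixed proportion of $A^2\cap T$
lies in the kernel of a root $\alpha$, and multiply these elements by $a$.
Assume for this sketch that the products are regular. In the adjoint
representation they share the eigenvalue $\lambda=\alpha(a)\ne1$, and so do
their conjugates. Now $T$ has at least about $|A|/|A^2\cap T|$ conjugates
under $A$, and distinct tori have no regular element in common. The unknown
number $|A^2\cap T|$ cancels, and we find about $|A|$ elements of a small
power of $A$ on the hypersurface
$$
\det(x-\lambda)=0\;.
$$
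This hypersurface misses the identity, so it does not contain $L$.

Thus it suffices to know that a hypersurface cannot carry a fixed proportion
of a set which does not grow. That is far weaker than the Larsen--Pink
inequality, and in Section~\ref{sec:closed} we prove it for every finite
simple linear group by counting spanning tuples. Sections~\ref{sec:regular}
and~\ref{sec:tori} carry out the argument just sketched, which shows that
$A^4$ is dense in a regular conjugacy class. A standard character estimate
finishes the proof in Section~\ref{sec:proof}. The last section is needed
only for Theorem~\ref{polynomial}.

The use of the eigenvalue $\lambda$ is, as far as we know, new. Several other
ideas have precedents. The chain in Lemma~\ref{cosets} is a simple case of
the escape argument of Eskin, Mozes and Oh \cite{EMO}. De Saxc\'e \cite{Sa}
uses estimates of Larsen--Pink type in codimension one for simple Lie groups.
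Schildkraut \cite{Sch} passes from linear subspaces to subgroups when looking
for abelian structure in approximate groups.

\section{Notation}
\label{sec:notation}

The field $\BF$ is algebraically closed. We write $A^k$ for the set of
products of $k$ elements of $A$, with $A^0=\{1\}$. Constants implied by
$O(\cdot)$ are absolute. The minimal degree of a nontrivial irreducible
complex character of a finite group $L$ is denoted by $\kappa(L)$.

\begin{fact} \label{combinatorics}
  Let $S$ be a nonempty subset of a finite group $L$.
  \begin{enumerate}[\indent(a)]
  \item \label{Ruzsa} {\rm(Ruzsa, see \cite[Section~3]{He3})}
    If $|S^3|\le K|S|$ and $A=S\cup S^{-1}\cup\{1\}$, then
    $|A^k|\le(3K)^{3k}|A|$ for all $k\ge1$.
  \item \label{Freiman} {\rm(Freiman \cite{Fr})}
    If $|S^2|<\frac32|S|$, then $SS^{-1}$ is a subgroup of order $|S^2|$
    which is normalised by $S$.
  \item \label{Gowers} {\rm(Gowers \cite{Go}, Nikolov--Pyber \cite{NP})}
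    If $|S|>|L|/\kappa(L)^{1/3}$, then $S^3=L$.
  \end{enumerate}
\end{fact}

\section{Concentration in closed sets}
\label{sec:closed}

In this section $L$ is any finite simple subgroup of $GL(n,\BF)$, and
$A\ni1$ is a generating set of $L$. We show that a set lying on a hypersurface
which does not contain $L$ grows when multiplied by a bounded power of $A$.

Fix $d\ge1$. Let $\CP$ be the space of polynomials of degree at most $d$ in
the $n^2$ matrix entries. Its dimension is at most $D=(d+1)^{n^2}$.

\begin{defn}
  A subset $W\subseteq L$ is \emph{closed} if it is the set of common zeros
  in $L$ of some members of $\CP$. We denote by $\delta(W)$ the dimension of
  the space of functions $W\to\BF$ obtained by restricting $\CP$.
\end{defn}

Intersections of closed sets are closed, so each subset of $L$ lies in a
smallest closed set, its \emph{closure}. Left and right translates of closed
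sets are closed, because translation is a linear map of the matrix entries.
If $W'\subsetneq W$ are closed, then some member of $\CP$ vanishes on $W'$ but
not on $W$, hence
\begin{equation} \label{eq:chain}
  0\le\delta(W')<\delta(W)\le D\;.
\end{equation}
In particular we may take $h=D$ in the following lemma.

\begin{lem} \label{cosets}
  Suppose that every chain of closed subgroups of $L$ has at most $h$ strict
  inclusions. If $H$ is a proper closed subgroup, then $A^h$ meets at least
  $|A|^{1/h}$ left cosets of $H$.
\end{lem}

\begin{proof}
  The subgroups $H_i=\bigcap_{g\in A^i}gHg^{-1}$ are closed, and
  $L>H_0\ge H_1\ge\cdots$. Hence $H_i=H_{i+1}$ for some $i<h$. Since
  $H_{i+1}=\bigcap_{a\in A}aH_ia^{-1}$, the set $A$ normalises $H_i$.
  As $L$ is simple, $H_i=1$.

  Intersect the subgroups $gHg^{-1}$, $g\in A^i$, one at a time, omitting
  those which change nothing. We obtain $g_1,\dots,g_h\in A^{h-1}$, not
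  necessarily distinct, with $\bigcap_jg_jHg_j^{-1}=1$. The map
  $a\mapsto(ag_1H,\dots,ag_hH)$ is then injective on $A$, and the lemma
  follows.
\end{proof}

\begin{thm}[Hypersurface Theorem] \label{hypersurface}
  There is a positive integer $m=m(n,d)$ such that, whenever $X$ is contained
  in a proper closed subset of $L$, we have
  $$
  |A^mX|\ge2^{-m}\,|A|^{1/m}\,|X|\;.
  $$
\end{thm}

\begin{proof}
  Let $\emptyset\ne X\subseteq Z$, where $Z\ne L$ is closed. Choose a closed
  set $W\subseteq Z$ for which $2^{-\delta(W)}|X\cap W|$ is maximal, and put
  $Y=X\cap W$. Then $W\neq\emptyset$, and comparison with $Z$ gives
  $|Y|\ge2^{1-D}|X|$. By \eqref{eq:chain} and maximality, a closed proper
  subset of $W$ contains at most half of $Y$.

  There are at least $(|Y|/2)^D$ tuples $(y_1,\dots,y_D)$ of elements of $Y$
  whose closure is $W$. Indeed, choose the $y_i$ in turn. As long as the
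  closure of the earlier ones is not $W$, take $y_i$ outside that closure,
  and afterwards take it arbitrarily. Each step allows at least $|Y|/2$
  choices, and by \eqref{eq:chain} we reach $W$ within $D$ steps.

  Translating by $g\in A^D$, we get equally many $D$-tuples of elements of
  $A^DX$ whose closure is $gW$. The stabiliser
  $$
  H=\{g\in L\mid gW=W\}=\bigcap_{x\in W}Wx^{-1}
  $$
  is a closed subgroup, and it is proper because $\emptyset\ne W\ne L$. By
  Lemma~\ref{cosets} there are at least $|A|^{1/D}$ distinct sets $gW$ with
  $g\in A^D$. A tuple has only one closure, so
  $$
  |A|^{1/D}\big(|Y|/2\big)^D\le|A^DX|^D\;.
  $$
  Thus $|A^DX|\ge2^{-D}|A|^{1/D^2}|X|$, and $m=D^2$ will do.
\end{proof}

\section{Regular elements}
\label{sec:regular}

Here we collect what we need about groups of Lie type. Let $L$ be a finite
simple group of Lie type of rank $r$. Then $L=[G^\sigma,G^\sigma]$, where $G$
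is an adjoint simple algebraic group over $\BF=\overline{\BF}_p$ and $\sigma$
is a Frobenius map. This means that some power $\sigma^k$ is a standard
Frobenius map over a field of $q^k$ elements. The real number $q$ is
irrational for the Suzuki and Ree groups.

Let $\ell\le2r$ be the rank of $G$, let $n=O(r^2)$ be its dimension and let
$w\le2^n$ be the order of its Weyl group. We regard $G$ as a subgroup of
$GL(n,\BF)$ through the adjoint representation. \emph{Regular} will mean
regular semisimple.

\begin{fact} \label{Lie}
  Let $T$ be a maximal torus of $G$.
  \begin{enumerate}[\indent(a)]
  \item \label{roots}
    We have $|N_G(T):T|=w$, and $T$ has $n-\ell$ roots. The eigenvalues of
    $t\in T$ are the values $\alpha(t)$ of the roots, together with $\ell$
    further eigenvalues $1$.
  \item \label{regular}
    Every $g\in G$ has the eigenvalue $1$ with algebraic multiplicity at
    least $\ell$. Equality holds exactly when $g$ is regular, and then $g$
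    lies in a unique maximal torus.
  \item \label{orders}
    We have $|G^\sigma:L|\le n$ and $|G^\sigma|\le(q+1)^n$.
  \item \label{stable}
    There exist $\sigma$-stable maximal tori. If $T$ is one, then
    $|T^\sigma|\le(q+1)^\ell$. Its character group $\Lambda$ is the root
    lattice, $\sigma$ acts on $\Lambda\otimes\BR$ as $q$ times an isometry,
    and the characters trivial on $T^\sigma$ form the sublattice
    $(\sigma-1)\Lambda$.
  \item \label{LS}
    If $q\ge10$, then $\kappa(L)\ge q^\ell/3$.
  \end{enumerate}
\end{fact}

For \eqref{roots} and \eqref{regular} see \cite[\S\S12--13]{Bo}. For
\eqref{orders} and \eqref{stable} see \cite[Chapters~1--3]{Ca} and
\cite[Part~III]{MT}. Part \eqref{LS} is read off from the bounds of Landazuri
and Seitz \cite{LS}, tabulated in \cite[Table~5.3.A]{KL}.

\begin{defn}
  An element $g\in G$ is \emph{very regular} if $g,g^2,\dots,g^n$ are all
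  regular.
\end{defn}

Let $\Omega\subset\BF$ be the set of roots of unity of order at most $n$, so
that $|\Omega|\le n^2$. An element $t$ of a maximal torus is very regular
exactly when $\alpha(t)\notin\Omega$ for all roots $\alpha$.

From now on closed subsets of $L$ are defined with $d=n^3$.

\begin{lem} \label{exist}
  If $q\ge3n^4$, then the elements of $L$ which are not very regular form a
  proper closed subset of $L$.
\end{lem}

\begin{proof}
  Let $\Delta(g)$ be the coefficient of $z^\ell$ in $\det(z+1-g)$. By
  Fact~\ref{Lie}.\eqref{regular} our subset is the zero set of
  $\prod_{j=1}^n\Delta(g^j)$, a polynomial of degree at most $n^3$. It remains
  to find one very regular element in $L$.

  Let $T$ be a $\sigma$-stable maximal torus and $\alpha$ a root, and put
  $k=|\alpha(T^\sigma)|$. The character $k\alpha$ is trivial on $T^\sigma$, so
  $k\alpha=(\sigma-1)\chi$ with $0\ne\chi\in\Lambda$. A nonzero vector of the
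  root lattice is at least as long as a short root. Hence
  $$
  k\|\alpha\|\ge(q-1)\|\chi\|\ge(q-1)\|\alpha\|/\sqrt3\;,
  $$
  and $k\ge q/2$. Therefore the homomorphism $\alpha$ takes at least $q/(2n)$
  values on $T\cap L$. It follows that the proportion of $t\in T\cap L$ for
  which some $\alpha(t)$ lies in $\Omega$ is at most
  $n\cdot n^2\cdot2n/q<1$.
\end{proof}

\section{Covering tori}
\label{sec:tori}

This section contains the heart of the proof. Let $A$ be a symmetric
generating set of $L$ containing $1$, and put $\theta=1/(2n^4w)$.

\begin{defn}
  The set $A$ is \emph{scattered} if each proper closed subset of $L$ contains
  at most $\theta|A|$ elements of $A^{4n}$.
\end{defn}

For a maximal torus $T$, let $\nu(T)$ be the number of distinct tori
$gTg^{-1}$ with $g\in A$. Then $A$ meets at most $w\,\nu(T)$ left cosets of
$T$. If $x,y\in A$ lie in the same coset, then $x^{-1}y\in A^2\cap T$. Hence
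\begin{equation} \label{eq:orbit}
  |A|\le w\,\nu(T)\,|A^2\cap T|\;.
\end{equation}

\begin{lem}[Pivot Lemma] \label{pivot}
  Let $A$ be scattered, and let $T$ be a maximal torus containing a very
  regular element $a\in A^4$. Then at least half of the elements of
  $A^2\cap T$ are very regular.
\end{lem}

\begin{proof}
  For a root $\alpha$ and $\lambda\in\BF$ put
  $$
  Y(\alpha,\lambda)=
  \big\{y\in A^{4n-2}\cap T\;\big|\;y\text{ is regular and }
  \alpha(y)=\lambda\big\}\;.
  $$
  Suppose that this set is nonempty. Then $\lambda\ne1$, so the equation
  $\det(x-\lambda)=0$ defines a proper closed subset of $L$. That subset
  contains all the sets $gY(\alpha,\lambda)g^{-1}\subseteq A^{4n}$ with
  $g\in A$. Two of these are disjoint if the corresponding tori $gTg^{-1}$
  differ, since they consist of regular elements. As $A$ is scattered, we get
  $\nu(T)\,|Y(\alpha,\lambda)|\le\theta|A|$. By \eqref{eq:orbit},
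  \begin{equation} \label{eq:Y}
    |Y(\alpha,\lambda)|\le\theta w\,|A^2\cap T|\;.
  \end{equation}

  Now suppose that $t\in A^2\cap T$ is not very regular, say
  $\alpha(t)=\zeta\in\Omega$. For each root $\beta$ the $n$ values
  $\beta(ta^j)$, $0\le j<n$, are distinct, so at most one of them equals $1$.
  There are fewer than $n$ roots, hence $ta^j$ is regular for some such $j$.
  Since $ta^j\in A^{4n-2}$, we have
  $$
  t\in Y\big(\alpha,\zeta\alpha(a)^j\big)\,a^{-j}\;.
  $$
  There are at most $n^4$ triples $(\alpha,\zeta,j)$. By \eqref{eq:Y} the
  number of such $t$ is at most
  $n^4\theta w\,|A^2\cap T|=\frac12|A^2\cap T|$.
\end{proof}

\begin{prop} \label{dense}
  If $A$ is scattered and $q\ge3n^4$, then $L$ has a conjugacy class $\CC$ of
  regular elements such that
  $$
  \frac{|A^4\cap\CC|}{|\CC|}\ge\frac{|A|}{2w^2|A^2|}\;.
  $$
\end{prop}

\begin{proof}
  Let $\CT$ be the set of maximal tori which contain a very regular element of
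  $A^2$. By Lemma~\ref{exist} at most $\theta|A|<|A|$ elements of $A$ fail to
  be very regular, so $\CT\neq\emptyset$. If $T\in\CT$ and $g\in A$, then
  $gTg^{-1}$ contains a very regular element of $A^4$. It also contains
  $1\in A^2$, so Lemma~\ref{pivot} gives $gTg^{-1}\in\CT$. Since $A$ generates
  $L$, the set $\CT$ is invariant under conjugation by $L$.

  Choose $T\in\CT$ with $\tau=|A^2\cap T|$ minimal. By Lemma~\ref{pivot} each
  $L$-conjugate of $T$ contains at least $\tau/2$ regular elements of $A^2$,
  and no regular element lies in two of them. Hence
  $|L:N_L(T)|\le2|A^2|/\tau$.

  Let $\CC$ be the class of a regular element $a\in A^2\cap T$. Then
  $$
  |\CC|\le|L:L\cap T|\le w\,|L:N_L(T)|\le\frac{2w|A^2|}{\tau}\;.
  $$
  On the other hand, $gag^{-1}$ determines the torus $gTg^{-1}$, and it lies in
  $A^4$ when $g\in A$. By \eqref{eq:orbit} we obtain
  $$
  |A^4\cap\CC|\ge\nu(T)\ge\frac{|A|}{w\tau}\;.
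  $$
  The proposition follows on dividing.
\end{proof}

\section{Growth in groups of Lie type}
\label{sec:proof}

Multiplication by a dense subset of a large conjugacy class causes growth.
This is a well-known consequence of the orthogonality relations, and we
include the argument.

\begin{lem} \label{mixing}
  Let $\CC$ be the conjugacy class of $a\in L$. For nonempty sets
  $A\subseteq L$ and $B\subseteq\CC$ we have
  $$
  \frac{|B|}{|\CC|}\le\frac{|AB|}{|A|}
  \left(\frac{|A|}{|L|}+\frac{|C_L(a)|^{1/2}}{\kappa(L)}\right)\;.
  $$
\end{lem}

\begin{proof}
  Consider the operator $Mf(x)=|\CC|^{-1}\sum_{c\in\CC}f(xc)$ on $\ell^2(L)$.
  By Schur's lemma it acts on the $\chi$-isotypic component of the right
  regular representation as the scalar $\chi(a)/\chi(1)$. As
  $\sum_\chi|\chi(a)|^2=|C_L(a)|$, its norm on the functions of sum zero is at
  most $\rho=|C_L(a)|^{1/2}/\kappa(L)$. Splitting off the constant parts of the
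  indicator functions, we get
  $$
  \frac{|A||B|}{|\CC|}\le\langle M1_{AB},1_A\rangle\le
  \frac{|A||AB|}{|L|}+\rho\sqrt{|A||AB|}\;.
  $$
  Now use $\sqrt{|A||AB|}\le|AB|$ and divide by $|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Assume that $S^3\ne L$, and put $K=|S^3|/|S|$. Let $m=m(n,n^3)$ be the
  integer of Theorem~\ref{hypersurface}. We shall prove that
  \begin{equation} \label{eq:goal}
    |S|\le K^{O((m+n)^2)}\;.
  \end{equation}
  Since $|S|\ge2$, this gives $|S^3|>|S|^{1+\e}$ with $\e=c/(m+n)^2$ for an
  absolute constant $c>0$. As $n$ is bounded in terms of $r$, the theorem
  follows.

  First note that $K\ge\frac32$. Otherwise $SS^{-1}$ would be a nontrivial
  normal subgroup of order $|S^2|$ by
  Fact~\ref{combinatorics}.\eqref{Freiman}, and we would have $S^2=L$.
  Consequently $3\le K^3$, and both $w$ and $1/\theta$ are at most $K^{O(n)}$.
  Put $A=S\cup S^{-1}\cup\{1\}$. By Fact~\ref{combinatorics}.\eqref{Ruzsa} we
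  have $|A^k|\le K^{12k}|A|$ for all $k\ge1$.

  Suppose that $A$ is not scattered. Then some $X\subseteq A^{4n}$ with
  $|X|>\theta|A|$ lies in a proper closed subset of $L$.
  Theorem~\ref{hypersurface} gives
  $$
  K^{12(m+4n)}|A|\ge|A^mX|\ge2^{-m}\theta\,|A|^{1+1/m}\;,
  $$
  and \eqref{eq:goal} follows.

  Suppose next that $A$ is scattered. Since $|S|\le(q+1)^n$, it is enough to
  prove that $q\le K^{O(n)}$, and we may assume that $q\ge3n^4$. Take the class
  $\CC$ of Proposition~\ref{dense} and an element $a\in\CC$. The unique maximal
  torus $T$ containing $a$ is $\sigma$-stable and is normalised by $C_L(a)$.
  By Fact~\ref{Lie},
  $$
  |C_L(a)|\le w|T^\sigma|\le w(q+1)^\ell\le2wq^\ell
  \qquad\text{and}\qquad\kappa(L)\ge q^\ell/3\;.
  $$
  Hence $|C_L(a)|^{1/2}/\kappa(L)\le5wq^{-1/2}$. Moreover, as $S^3\ne L$,
  Fact~\ref{combinatorics}.\eqref{Gowers} yields
  $|A|/|L|\le3|S|/|L|\le5q^{-1/3}$. Applying Lemma~\ref{mixing} to
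  $B=A^4\cap\CC$ we obtain
  $$
  \frac1{2w^2K^{24}}\le\frac{|B|}{|\CC|}\le
  \frac{|A^5|}{|A|}\big(5q^{-1/3}+5wq^{-1/2}\big)\le10wK^{60}q^{-1/3}\;.
  $$
  Thus $q\le(20w^3K^{84})^3\le K^{O(n)}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{diameter}]
  Since $S$ is symmetric, each set $S^{3^i}$ contains $S$ and so generates
  $L$. By induction, either $S^{3^i}=L$ or $|S^{3^i}|\ge2^{(1+\e)^i}$. The
  diameter is therefore at most $3(\log_2|L|)^{\log3/\log(1+\e)}$. As
  $|L|\ge60$, this is less than $(\log|L|)^{c(r)}$ for a suitable $c(r)$.
\end{proof}

\section{Dependence on the rank}
\label{sec:rank}

By \eqref{eq:goal}, the only obstacle to a polynomial exponent is the value
$m=D^2$ in Theorem~\ref{hypersurface}. We now lower it by multiplying
polynomials together. The argument combines the random sampling of Dudley's
packing bound \cite{Du} with the count of zero-patterns due to R\'onyai, Babai
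and Ganapathy \cite{RBG}.

We return to the setting of Section~\ref{sec:closed}. An $\BF$-space is not a
finite union of proper subspaces, so each closed set is the zero set in $L$ of
a single member of $\CP$.

\begin{lem} \label{short-chains}
  In Lemma~\ref{cosets} one can take $h=O\big(n^2\log(2nd)\big)$.
\end{lem}

\begin{proof}
  Let $H_0<H_1<\dots<H_k$ be closed subgroups. Write $\delta_e(W)$ for the
  dimension of the space of functions on $W$ given by polynomials of degree at
  most $e$. This number is invariant under translation of $W$.

  Let $f\in\CP$ have zero set $H_{i-1}$, and let $x\in H_i\setminus H_{i-1}$.
  The multiples of $f$ vanish on $H_{i-1}$, while $f$ has no zero on
  $xH_{i-1}$. Hence
  $$
  \delta_{e+d}(H_i)\ge\delta_{e+d}(H_{i-1})+\delta_e(xH_{i-1})
  \ge2\delta_e(H_{i-1})\;.
  $$
  It follows that $2^k\le\delta_{kd}(H_k)\le(kd+1)^{n^2}$, which gives the
  stated bound on $k$.
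\end{proof}

\begin{prop} \label{better-m}
  Theorem~\ref{hypersurface} holds with $m=O\big(n^4\log(2nd)\big)$.
\end{prop}

\begin{proof}
  Let $X$ and $Z$ be as in the proof of that theorem. This time choose a closed
  $W\subseteq Z$ maximising $(1-1/D)^{\delta(W)}|X\cap W|$. Then
  $|X\cap W|\ge|X|/4$, and each closed proper subset of $W$ misses at least
  $|X|/(4D)$ elements of $X\cap W$.

  Take $h$ from Lemma~\ref{short-chains}, and let $g_1W,\dots,g_NW$ be the
  distinct translates of $W$ by elements $g_i\in A^h$. As before,
  Lemma~\ref{cosets} gives $N\ge|A|^{1/h}>1$. Put $R=|A^hX|/|X|$. For $i\ne j$
  the set $W\cap g_j^{-1}g_iW$ is a closed proper subset of $W$, so
  $g_jW\setminus g_iW$ contains a proportion at least $1/(4DR)$ of $A^hX$.

  Choose $s=\lceil8DR\log N\rceil$ elements $u_1,\dots,u_s$ of $A^hX$
  independently and uniformly at random. The probability that they all miss
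  one of the sets $g_jW\setminus g_iW$ is at most $N(N-1)e^{-s/(4DR)}<1$. Fix a
  choice which meets every such set. Let $f\in\CP$ have zero set $W$, and put
  $$
  Q_i(x)=\prod_{k:\;u_k\notin g_iW}f(xu_k)\;.
  $$
  Then $Q_i(g_j^{-1})\ne0$ exactly when $i=j$. Hence the $Q_i$ are linearly
  independent polynomials of degree at most $sd$, and
  $$
  N^{1/n^2}\le sd+1\le18\,dDR\log N\le36\,n^2dDR\,N^{1/(2n^2)}\;.
  $$
  We conclude that $R\ge|A|^{1/(2n^2h)}/(36n^2dD)$. Any integer $m$ which is at
  least $2n^2h$ and at least $\log_2(36n^2dD)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polynomial}]
  With $d=n^3$ and $n=O(r^2)$, Proposition~\ref{better-m} gives
  $m=O\big(r^8\log(2r)\big)$. The exponent in \eqref{eq:goal} is then
  $O(r^{17})$.
\end{proof}

\begin{thebibliography}{BDH2}

\bibitem[BS]{BS} L. Babai, \'A. Seress,
\emph{On the diameter of permutation groups},
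European J. Combin. 13 (1992), 231--243.

\bibitem[BDH1]{BDH1} J. Bajpai, D. Dona, H. A. Helfgott,
\emph{Growth estimates and diameter bounds for untwisted classical groups},
arXiv:2110.02942.

\bibitem[BDH2]{BDH2} J. Bajpai, D. Dona, H. A. Helfgott,
\emph{New dimensional estimates for subvarieties of linear algebraic groups},
arXiv:2308.09197.

\bibitem[Bo]{Bo} A. Borel,
\emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[Br]{Br} E. Breuillard,
\emph{Approximate subgroups and super-strong approximation},
arXiv:1407.3158.

\bibitem[BGT]{BGT} E. Breuillard, B. Green, T. Tao,
\emph{Approximate subgroups of linear groups},
Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem[Ca]{Ca} R. W. Carter,
\emph{Finite groups of Lie type: conjugacy classes and complex characters},
Wiley, 1985.

\bibitem[Di]{Di} O. Dinai,
\emph{Growth in $SL_2$ over finite fields},
J. Group Theory 14 (2011), 273--297.

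\bibitem[Du]{Du} R. M. Dudley,
\emph{Central limit theorems for empirical measures},
Ann. Probab. 6 (1978), 899--929.

\bibitem[EMO]{EMO} A. Eskin, S. Mozes, H. Oh,
\emph{On uniform exponential growth for linear groups},
Invent. Math. 160 (2005), 1--30.

\bibitem[Fr]{Fr} G. A. Freiman,
\emph{Groups and the inverse problems of additive number theory} (Russian),
in: Number-theoretic studies in the Markov spectrum and in the structural
theory of set addition, Kalinin. Gos. Univ., 1973, 175--183.

\bibitem[Go]{Go} W. T. Gowers,
\emph{Quasirandom groups},
Combin. Probab. Comput. 17 (2008), 363--387.

\bibitem[He1]{He1} H. A. Helfgott,
\emph{Growth and generation in $SL_2(\mathbb Z/p\mathbb Z)$},
Ann. of Math. 167 (2008), 601--623.

\bibitem[He2]{He2} H. A. Helfgott,
\emph{Growth in $SL_3(\mathbb Z/p\mathbb Z)$},
J. Eur. Math. Soc. 13 (2011), 761--851.

\bibitem[He3]{He3} H. A. Helfgott,
\emph{Growth in groups: ideas and perspectives},
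Bull. Amer. Math. Soc. 52 (2015), 357--413.

\bibitem[Hr]{Hr} E. Hrushovski,
\emph{Stable group theory and approximate subgroups},
J. Amer. Math. Soc. 25 (2012), 189--243.

\bibitem[HW]{HW} E. Hrushovski, F. Wagner,
\emph{Counting and dimensions},
in: Model theory with applications to algebra and analysis, Vol.~2,
Cambridge Univ. Press, 2008, 161--176.

\bibitem[KL]{KL} P. Kleidman, M. Liebeck,
\emph{The subgroup structure of the finite classical groups},
Cambridge Univ. Press, 1990.

\bibitem[LS]{LS} V. Landazuri, G. M. Seitz,
\emph{On the minimal degrees of projective representations of the finite
Chevalley groups},
J. Algebra 32 (1974), 418--443.

\bibitem[LP]{LP} M. J. Larsen, R. Pink,
\emph{Finite subgroups of algebraic groups},
J. Amer. Math. Soc. 24 (2011), 1105--1158.

\bibitem[MT]{MT} G. Malle, D. Testerman,
\emph{Linear algebraic groups and finite groups of Lie type},
Cambridge Univ. Press, 2011.

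\bibitem[NP]{NP} N. Nikolov, L. Pyber,
\emph{Product decompositions of quasirandom groups and a Jordan type theorem},
J. Eur. Math. Soc. 13 (2011), 1063--1077.

\bibitem[PS]{PS} L. Pyber, E. Szab\'o,
\emph{Growth in finite simple groups of Lie type},
J. Amer. Math. Soc. 29 (2016), 95--146; arXiv:1005.1858.

\bibitem[RBG]{RBG} L. R\'onyai, L. Babai, M. K. Ganapathy,
\emph{On the number of zero-patterns of a sequence of polynomials},
J. Amer. Math. Soc. 14 (2001), 717--735.

\bibitem[Sa]{Sa} N. de Saxc\'e,
\emph{A product theorem in simple Lie groups},
Geom. Funct. Anal. 25 (2015), 915--941.

\bibitem[Sch]{Sch} C. Schildkraut,
\emph{Abelian structure in approximate groups and Alon's conjecture on Ramsey
Cayley graphs},
arXiv:2512.15125.

\bibitem[Tao]{Tao} T. Tao,
\emph{Expansion in finite simple groups of Lie type},
Grad. Stud. Math. 164, Amer. Math. Soc., 2015.

\bibitem[Va]{Va} P. P. Varj\'u,
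\emph{Expansion in $SL_d(\mathcal O_K/I)$, $I$ square-free},
J. Eur. Math. Soc. 14 (2012), 273--305.

\end{thebibliography}

\end{document}
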